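\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\E}{\mathbb{E}}

\title{Sparsifying Hypergraph Cuts without Counting Them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kogan and Krauthgamer proved that every weighted $r$-uniform hypergraph on
$n$ vertices has a $(1\pm\eps)$-cut-sparsifier with
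$O(\eps^{-2}n(r+\log n))$ hyperedges. We give a short elementary proof of
this theorem, in the stronger form $O(\eps^{-2}n\log n)$ due to Chen, Khanna
and Nagda. The proof needs neither edge strengths nor a bound on the number
of near-minimum cuts. Replacing its one union bound by a VC-dimension
estimate improves the size to the optimal $O(\eps^{-2}n)$, which appears to
be new.
\end{abstract}

\section{Introduction}

Many computations on a large network depend only on the weights of its cuts.
For them, the network can be replaced by a much smaller one whose cuts weigh
about the same. To make this precise, let $H=(V,E,w)$ be a hypergraph with
$n=|V|$ vertices and positive weights. For $S\subseteq V$, let $\delta(S)$ be
the set of hyperedges that meet both $S$ and $V\setminus S$. An
\emph{$\eps$-sparsifier} of $H$ is a weight function $w':E\to\R_{\ge0}$ such
that
\[
  \forall S\subseteq V,\qquad
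  |w'(\delta(S))-w(\delta(S))|\le\eps\cdot w(\delta(S)),
\]
where $w(D)=\sum_{e\in D}w_e$. We identify $w'$ with the subhypergraph formed
by the hyperedges of nonzero weight, and call their number its \emph{size}.

\paragraph{Graphs.}
Bencz\'ur and Karger~\cite{BK96,BK02} showed that graphs have sparsifiers of
size $O(\eps^{-2}n\log n)$. Their proof has three parts. A contraction
algorithm bounds the number of near-minimum cuts~\cite{Kar93}; a
decomposition into well-connected pieces assigns each edge a \emph{strength},
which sets its sampling probability; and a Chernoff bound is applied to each
layer of that decomposition. By linear-algebraic means, Batson, Spielman and
Srivastava~\cite{BSS12} reduced the size to $O(\eps^{-2}n)$. This is optimal
for $\eps>1/\sqrt n$~\cite{AKW14}.

\paragraph{Hypergraphs.}
Kogan and Krauthgamer~\cite{KK15} carried out the same three steps for
hyperedges of cardinality at most $r$, and obtained size
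$O(\eps^{-2}n(r+\log n))$. Most of their effort goes into counting cuts.
Chen, Khanna and Nagda~\cite{CKN20} removed the dependence on $r$ by taking
strengths in a carefully weighted auxiliary graph. Quanrud~\cite{Qua24} found
a more direct route to such a bound, in which strengths are defined, and cuts
are counted, using multiway partitions. It is the simplest previous proof we
know, and it still has all three parts.

\subsection{Our Results}

We first prove the sparsification theorem of~\cite{KK15}, for arbitrary
weights and every $\eps\in(0,1)$, with the better size bound
$O(\eps^{-2}n\log n)$. The idea is to draw the random sample first and repair
it afterwards. Every hyperedge gets a random sign, and its weight moves up or
down accordingly until it has doubled or vanished. Whenever the signs across
some cut are out of balance, we split the vertex set along that cut and
freeze the hyperedges that cross it. All cuts are then preserved by
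construction, and it only remains to show that few hyperedges freeze. This
takes one union bound, because there are only $n^{O(n)}$ ways to split $n$
vertices repeatedly. The complete proof is in Section~\ref{sec:main}. Its only
outside tool is the maximal inequality for supermartingales.

\medskip
Second, we show that the same algorithm gives size $O(\eps^{-2}n)$, whatever
the cardinalities of the hyperedges. To our knowledge, no linear bound was
known for general hypergraphs. This refinement, proved in
Section~\ref{sec:linear}, relies on two textbook facts and is not needed for
the first result.

\medskip
Like the theorem of~\cite{KK15}, both results are existence statements. The
construction in~\cite{KK15} also runs in polynomial time, whereas ours
searches over cuts and we make no such claim for it. We do not address the
streaming lower bound for \textsc{Max-Cut} in that paper.

\paragraph{Related Work.}
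Several of our ingredients are borrowed. Repeated halving with geometrically
growing errors goes back at least to Talagrand~\cite{Tal90}. We use it as in
the recent linear-size sparsifiers for $\ell_1$ norms~\cite{RR26} and abelian
Cayley graphs~\cite{BKMT26}, where the halving step comes from volume
estimates for convex bodies. Setting some edges aside and sampling the rest
is also standard, see e.g.~\cite{ADK16,KPS24,LMW26}, but there the exempt
edges are chosen before the coins are tossed. Closer to our approach,
Vaughn~\cite{Vau26} draws random signs and accepts or skips each one
according to a matrix barrier, in order to sparsify graphs spectrally.
Summing a weighted cut over unweighted layers resembles the layering
in~\cite{BK02}. The fact that a partition can be refined only $n-1$ times is
an instance of the chain length studied in~\cite{BG25}. Finally, chaining
arguments yield the stronger notion of spectral hypergraph
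sparsifiers~\cite{JLS23,Lee23}, most recently with size
$O(\eps^{-2}n\log n)$~\cite{LZ26}.

\section{Sparsifying Cuts in Hypergraphs}
\label{sec:main}

The following theorem contains that of~\cite{KK15}, since it places no limit
on the cardinality of the hyperedges.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$, every weighted hypergraph on $n$ vertices has an
$\eps$-sparsifier of size $O(\eps^{-2}n\log n)$.
\end{theorem}

Hyperedges with fewer than two vertices cross no cut, so we discard them and
assume $n\ge2$. We will describe a step that removes a constant fraction of
the hyperedges, and then iterate it.

\subsection{A Randomized Halving Algorithm}

Fix a tolerance $\gamma\in(0,1)$. Given signs $\sigma\in\{\pm1\}^E$, call a
set $D\subseteq E$ \emph{biased} if $|\sigma(D)|>\gamma|D|$, where
$\sigma(D)=\sum_{e\in D}\sigma_e$. Let $t_1<\dots<t_q$ be the distinct weights
in $H$, and let $t_0=0$.

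Algorithm~\ref{alg:halve} works in $q$ rounds and maintains a partition $\cP$
of $V$. During round $i$, a hyperedge $e$ is \emph{active} if $w_e\ge t_i$ and
$e$ is contained in a part of the current $\cP$. The while loop terminates,
because at most $n-1$ splits can occur in the whole execution.

\begin{algorithm}[ht]
\caption{\textsc{Halve}}\label{alg:halve}
\begin{algorithmic}[1]
\Require a hypergraph $H=(V,E,w)$ and a tolerance $\gamma$
\Ensure new weights $w'$
\State draw independent uniform signs $\sigma_e\in\{\pm1\}$ for all $e\in E$
\State $\cP\gets\{V\}$ and $w'\gets w$
\For{$i=1,\dots,q$}
  \While{some $U\in\cP$ has a bipartition $U=U'\sqcup U''$ such that the set
    $D$ of active hyperedges meeting both $U'$ and $U''$ is biased}
    \State replace $U$ by $U'$ and $U''$ in $\cP$, and declare the hyperedges
      of $D$ \emph{frozen}
  \EndWhile
  \State $w'_e\gets w'_e+\sigma_e(t_i-t_{i-1})$ for every active $e$
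    \label{line:update}
\EndFor
\State \Return $w'$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:correct}
For every choice of signs, $w'$ is a $\gamma$-sparsifier of $H$. Moreover,
$w'_e=0$ whenever $\sigma_e=-1$ and $e$ is never frozen.
\end{lemma}

\begin{proof}
A hyperedge $e$ is updated only in rounds with $t_i\le w_e$, and
\begin{equation}\label{eq:layers}
  \sum_{i:\,t_i\le w_e}(t_i-t_{i-1})=w_e .
\end{equation}
Hence $w'_e\ge0$. If $e$ is never frozen, then it is active in all these
rounds, so $w'_e=(1+\sigma_e)w_e$.

Now fix $S\subseteq V$, and let $A_i$ be the set of active hyperedges in
$\delta(S)$ at line~\ref{line:update} of round $i$. It is the disjoint union,
over $U\in\cP$, of the sets of active hyperedges that meet both $U\cap S$ and
$U\setminus S$. None of these sets is biased, since the while loop has ended.
Thus $|\sigma(A_i)|\le\gamma|A_i|$, and by~\eqref{eq:layers},
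\[
  |w'(\delta(S))-w(\delta(S))|
  =\Big|\sum_i(t_i-t_{i-1})\,\sigma(A_i)\Big|
  \le\gamma\sum_i(t_i-t_{i-1})\,|A_i|
  \le\gamma\, w(\delta(S)).\qedhere
\]
\end{proof}

\subsection{Few Hyperedges Freeze}
\label{sec:frozen}

A \emph{splitting sequence} starts from the partition $\{V\}$ and splits one
part in two at each of $n-1$ steps, ending with singletons. Read backwards,
it merges two parts at each step, so there are at most $\binom n2^{n-1}$ such
sequences. Each of them partitions $E$ into sets $L_1,\dots,L_{n-1}$, where
$L_j$ consists of the hyperedges that lie inside a part before step $j$ but
not after it.

Extend the splits made by the algorithm arbitrarily to a splitting sequence.
If the algorithm makes its $j$th split in round $i$, then this split freezes
the biased set
\begin{equation}\label{eq:Dj}
  D_j=\{e\in L_j: w_e\ge t_i\}.
\end{equation}
Put $D_j=\emptyset$ for the added splits. The set of all frozen hyperedges is
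then $F=D_1\sqcup\dots\sqcup D_{n-1}$.

\begin{lemma}\label{lem:frozen}
$\E|F|\le 12\gamma^{-2}n\ln n$.
\end{lemma}

\begin{proof}
Order $E$ by non-increasing weight, breaking ties in a fixed way. For a fixed
set $L\subseteq E$, let $T$ be the length of the longest biased prefix of $L$
in this order (zero if there is none), and let $Z(L)=\exp(\gamma^2T/4)$.

We first check that $\E Z(L)\le3$. Let $s_k$ be the sum of the first $k$
signs in $L$. Since $\cosh\gamma\le\exp(\gamma^2/2)$, the two sequences
$\exp(\pm\gamma s_k-\gamma^2k/2)$ are nonnegative supermartingales that start
at $1$. By Ville's maximal inequality, such a sequence ever reaches a value
$a>0$ with probability at most $1/a$. At $k=T$ we have $|s_T|\ge\gamma T$, so
one of the two is at least $\exp(\gamma^2T/2)=Z(L)^2$. Therefore
$\Pr[Z(L)\ge u]\le2/u^2$, and $\E Z(L)\le1+\int_1^\infty2u^{-2}\,du=3$.

By~\eqref{eq:Dj}, each nonempty $D_j$ is a biased prefix of $L_j$. Hence
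$\exp(\gamma^2|F|/4)\le\prod_jZ(L_j)$ for the splitting sequence produced by
the algorithm. Bound this product by its sum over \emph{all} splitting
sequences. In each fixed sequence the sets $L_j$ are disjoint, so the factors
$Z(L_j)$ are independent. With Jensen's inequality, we get
\[
  \exp\big(\gamma^2\E|F|/4\big)
  \le\E\exp\big(\gamma^2|F|/4\big)
  \le\binom n2^{n-1}3^{n-1}\le n^{3n}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:iterate}

Let $b=48n\ln n$. For a hypergraph on $V$ with $m>b$ hyperedges,
Lemma~\ref{lem:frozen} says that
\begin{equation}\label{eq:step}
  \E|F|\le m/4\qquad\text{when }\gamma=\sqrt{b/m}.
\end{equation}
By Lemma~\ref{lem:correct}, every surviving hyperedge is frozen or has sign
$+1$, so at most $m/4+m/2$ survive in expectation. Some choice of signs thus
gives a $\sqrt{b/m}$-sparsifier of size at most $3m/4$.

Starting from $H$, repeat this step until at most $256b/\eps^2$ hyperedges
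remain. The last step has tolerance below $\eps/16$, and each earlier
tolerance is at most $\sqrt{3/4}$ times the next. The tolerances $\gamma_s$
therefore satisfy
\[
  \sum_s\gamma_s\le\frac{\eps/16}{1-\sqrt{3/4}}<\frac\eps2 .
\]
Altogether, the weight of every cut is multiplied by a factor between
$\prod_s(1-\gamma_s)\ge1-\eps/2$ and
$\prod_s(1+\gamma_s)\le\exp(\eps/2)\le1+\eps$. \qed

\section{Sparsifiers of Linear Size}
\label{sec:linear}

The factor $\log n$ above came only from counting splitting sequences. We now
remove it, leaving the algorithm unchanged.

\begin{theorem}\label{thm:linear}
For every $\eps\in(0,1)$, every weighted hypergraph on $n$ vertices has an
$\eps$-sparsifier of size $O(\eps^{-2}n)$.
\end{theorem}

Recall that the \emph{VC dimension} of a family $\cB$ of subsets of $E$ is
the largest cardinality of a set $A\subseteq E$ that has $2^{|A|}$ distinct
intersections with members of $\cB$. We use two classical facts.

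\begin{fact}[{Dudley~\cite{Dud78}; see \cite[Section 8.3]{Ver18}}]
\label{fact:dudley}
There is an absolute constant $C\ge1$ such that, if a nonempty family $\cB$
of subsets of an $m$-element set has VC dimension at most $d$, where $d\ge1$,
then independent uniform signs $\sigma$ satisfy
$\E\max_{B\in\cB}|\sigma(B)|\le C\sqrt{dm}$.
\end{fact}

\begin{fact}[{see \cite[Section 6.1]{Mat02}}]\label{fact:cells}
Any $N\ge k$ hyperplanes divide $\R^k$ into at most
$\sum_{i=0}^k\binom Ni\le(3N/k)^k$ open cells.
\end{fact}

\subsection{The VC Dimension of Frozen Sets}

Let $\cB$ be the family of all sets of the form
\[
  B=\bigcup_{j=1}^{n-1}\{e\in L_j: w_e>\theta_j\},
\]
where $L_1,\dots,L_{n-1}$ come from a splitting sequence and the thresholds
$\theta_j\in\R$ differ from all the weights. This family depends on $H$ but
not on the signs.

\begin{lemma}\label{lem:vc}
The VC dimension of $\cB$ is less than $10n$.
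\end{lemma}

\begin{proof}
Choose a vertex $v_e$ in each hyperedge $e$ and, following~\cite{GMT15},
define the linear form $a_e(x)=\sum_{u\in e}(x_{v_e}-x_u)$ on $\R^V$. Its
value at an indicator vector $\one_S$ is $|e\setminus S|$ if $v_e\in S$, and
$-|e\cap S|$ otherwise. Hence $a_e(\one_S)\neq0$ if and only if
$e\in\delta(S)$.

Fix $B\in\cB$, and let $S_j$ be one of the two parts created at step $j$ of
its splitting sequence. For a small $\eta>0$, set
\[
  x=\sum_j\eta^j\,\one_{S_j},\qquad z=\sum_j\eta^j\theta_j\,\one_{S_j}.
\]
If $e\in L_j$, then $a_e(\one_{S_i})=0$ for all $i<j$, while
$c=a_e(\one_{S_j})$ is nonzero. As $\eta\to0$, we thus have
\[
  a_e(x)=\eta^j\big(c+O(\eta)\big),\qquad
  w_ea_e(x)-a_e(z)=\eta^j\big(c\,(w_e-\theta_j)+O(\eta)\big).
\]
Take $\eta$ small enough. Then for every $e\in E$ these two numbers are
nonzero, and they have the same sign exactly when $e\in B$.

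Both numbers are linear forms in $(x,z)\in\R^{2n}$ whose coefficients depend
only on $e$. So for a set $A$ of $10n$ hyperedges, $A\cap B$ is determined by
the cell that contains $(x,z)$ in a fixed arrangement of $20n$ hyperplanes.
By Fact~\ref{fact:cells}, there are at most $30^{2n}=900^n<2^{10n}$ such
intersections.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}

Run Algorithm~\ref{alg:halve} on a hypergraph with $m$ hyperedges. Let $F^+$
be the union of the sets $D_j$ with $\sigma(D_j)>0$, and $F^-$ the union of
the others. Both belong to $\cB$: by~\eqref{eq:Dj}, a threshold
$\theta_j\in(t_{i-1},t_i)$ selects $D_j$, and a threshold $\theta_j>t_q$
selects nothing from $L_j$. Since each nonempty $D_j$ is biased,
\[
  \gamma|F|\le\sum_j|\sigma(D_j)|=\sigma(F^+)-\sigma(F^-)
  \le2\max_{B\in\cB}|\sigma(B)| .
\]
Lemma~\ref{lem:vc} and Fact~\ref{fact:dudley} now give
$\E|F|\le2C\sqrt{10nm}/\gamma$. Thus~\eqref{eq:step} holds with $b=640C^2n$,
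and the iteration in Section~\ref{sec:iterate} yields an $\eps$-sparsifier of
size at most $256b/\eps^2=O(\eps^{-2}n)$. \qed

\subsection{Sparsifying CNF Formulas}

The reduction from SAT to hypergraph cuts in~\cite{KK15} inherits the
improvement.

\begin{corollary}
For every $\eps\in(0,1)$, every weighted CNF formula on $n$ variables has a
reweighted subformula with $O(\eps^{-2}n)$ clauses that preserves, within
factor $1\pm\eps$, the weight satisfied by every assignment.
\end{corollary}

\begin{proof}
Take as vertices the $2n$ literals and one extra vertex $f$. Represent each
clause by the hyperedge consisting of its literals and $f$. If $S$ is the set
of true literals of an assignment, then $\delta(S)$ corresponds exactly to
the satisfied clauses. Apply Theorem~\ref{thm:linear}.
\end{proof}

\section{Future Directions}

The argument leaves two natural problems open.

\begin{description}
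\item[Running Time.] The only expensive step of Algorithm~\ref{alg:halve} is
the search for a biased cut. Can a tractable test replace it, so that
sparsifiers of size $O(\eps^{-2}n)$ are found in polynomial time?

\item[Spectral Sparsifiers.] Lemma~\ref{lem:correct} uses the fact that a
hyperedge contributes either all of its weight to a cut or none. Does the
linear bound extend to the energies
$\sum_ew_e\max_{u,v\in e}(x_u-x_v)^2$ for all $x\in\R^V$?
\end{description}

\end{document}
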